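\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fl}{\mathbb{F}_{\ell}}

\begin{document}
\title{Homotopy fiber bundles with maximal variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The projective base of a smooth family of varieties of general type with maximal variation must itself be of general type. This is Viehweg's hyperbolicity conjecture, now a theorem. We show that no restriction on the base remains if the family is only assumed to be a homotopy fiber bundle with smooth total space. Over every smooth projective variety of positive dimension we construct such a family, in which all fibers are simply connected varieties of general type and each birational type occurs finitely many times. In particular, over the projective line and over any elliptic curve there are families of varieties of general type which are homotopic to differentiable fiber bundles and are not birationally isotrivial.
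\end{abstract}

\maketitle

Throughout this paper, varieties are defined over $\C$. Let $f:X\rightarrow B$ be a surjective morphism with connected fibers $X_b$ between smooth projective varieties. Following \cite{BK}, we call $f$ a \emph{homotopy fiber bundle} if $B$ is covered by open sets $N$, in the classical topology, such that the inclusion
\begin{equation*}
X_b\subset f^{-1}(N)
\end{equation*}
is a homotopy equivalence for all $b\in N$. The family has \emph{maximal variation} if a very general fiber is birational to at most countably many other fibers.

Every smooth morphism is a homotopy fiber bundle, by Ehresmann's theorem. Smooth morphisms also obey a strong hyperbolicity principle: if $f$ is smooth, has maximal variation and has fibers of general type, then $B$ is of general type. So over a projective space or an abelian variety, a family of maximal variation is forced to have singular fibers. It is natural to ask whether the homotopy type of the fibers is forced to degenerate as well, that is, whether the principle extends to homotopy fiber bundles. We show that it fails over every base.

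\begin{theorem}
\label{main}Let $B$ be a smooth projective variety of positive dimension. Then there exist a smooth projective variety $X$ and a flat homotopy fiber bundle $f:X\rightarrow B$ of maximal variation, all of whose fibers are simply connected varieties of general type.
\end{theorem}

Let us recall what is known in the positive direction. For families of curves, hyperbolicity is part of the Shafarevich conjecture. Viehweg and Zuo \cite{VZ}, extending work of Migliorini and Kov\'{a}cs, proved that a family of varieties of general type which is not birationally isotrivial has at least three singular fibers over $\PP^1$, and at least one over an elliptic curve. For bases of higher dimension the principle is known as Viehweg's hyperbolicity conjecture. It was proved by Campana and P\u{a}un \cite{CP} for canonically polarized fibers and by Popa and Schnell \cite{PS} for fibers of general type. Park \cite{Pa} has extended it to Whitney equisingular families with Gorenstein rational singularities. Such families need not be smooth, but they are topologically locally trivial.

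Fern\'{a}ndez de Bobadilla and Koll\'{a}r \cite{BK} conjectured that a homotopy fiber bundle with smooth total space is a smooth morphism, which would have answered our question affirmatively. The recent work of Schreieder and Wang \cite{SW} and of Corr\^{e}a, Koll\'{a}r, Schreieder and Wang \cite{CKSW1} shows instead that singular fibers can be invisible to topology. In particular, \cite{CKSW1} contains homotopy fiber bundles over an elliptic curve which are not smooth, with total spaces of every Kodaira dimension except the maximal one. These total spaces are birational to products with the elliptic curve, so they do not decide whether hyperbolicity survives.

When the base is a curve, Theorem \ref{main} combines with a result of \cite{CKSW1,CKSW2} to give the following.

\begin{corollary}
\label{curve}Over every smooth projective curve $B$ there is a family $f:X\rightarrow B$ of simply connected varieties of general type which is not birationally isotrivial, but is homotopic to a $C^{\infty}$ fiber bundle. The total space $X$ is smooth, projective and of general type.
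\end{corollary}

Thus the theorem of Viehweg and Zuo has no topological counterpart. As a by-product, the case of an elliptic curve gives a manifold of general type with a submersion to a real two-torus. Such a manifold answers \cite[Question 28]{CKSW1} affirmatively and the question in \cite[Remark 1.7]{Pi} negatively.

The variation in our families comes from a moving arrangement of hyperplanes, along which we take cyclic covers of degrees two and three. The following result is used to hide these covers from cohomology.

\begin{proposition}
\label{block}For $p=2$ and $p=3$, there is a smooth projective fourfold of general type with a free action of $\Z/p$ which is trivial on cohomology with coefficients in $\Fl$, for every prime $\ell\neq p$.
\end{proposition}

Modulo any given prime, this hides about half of the hyperplanes, and the remaining ones are too few to collide. The canonical ring, on the other hand, remembers all of them.

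The fourfolds are quotients of products of curves, in the manner of the varieties with vanishing holomorphic Euler characteristic of Ein and Lazarsfeld \cite{EL} and of Chen, Debarre and Jiang \cite{CDJ}. The device of twisting a branched cover by a free action, so that rational cohomology does not see the branching, appears in \cite{DJL} and \cite{CKSW2} for translations of an elliptic curve. Playing coprime multiplicities against each other is familiar from Dolgachev surfaces, and we claim no novelty for that idea.

We have not tried to keep the dimension small. Over a curve, our fibers have dimension $74$. We also do not know whether the general fiber in Theorem \ref{main} can be canonically polarized.

\section{Cohomologically trivial automorphisms}

This section is devoted to Proposition \ref{block}. We first recall three facts about quotients. If an automorphism of finite order of a complex manifold has eigenvalues $e^{2\pi i a_1},\dots,e^{2\pi i a_n}$ at a fixed point, with $0\leq a_i<1$, then its \emph{age} at that point is $\sum a_i$. Let a finite group $\Gamma$ act on a smooth connected variety $V$.

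\begin{itemize}
\item[(Q1)] If every nontrivial element has age at least one at each of its fixed points, then the action is free in codimension one and $V/\Gamma$ has canonical singularities. This is the Reid--Tai criterion \cite[(4.11)]{R}.

\item[(Q2)] If $\Gamma$ is generated by elements that have fixed points, then $\pi_1(V)\rightarrow\pi_1(V/\Gamma)$ is surjective \cite{A}.

\item[(Q3)] A resolution of $V/\Gamma$ has the same fundamental group as $V/\Gamma$ \cite[Theorem 7.8]{K1}.
\end{itemize}

We will need Proposition \ref{block} in the following more precise form. Note that (3) and (Q1) imply that $F$ is of general type.

\begin{proposition}
\label{block_proof}Let $p\in\{2,3\}$. There is a smooth projective fourfold $F$ with an action of $\langle g\rangle\times\langle\tau\rangle\cong(\Z/p)^2$ such that the following hold.

\begin{enumerate}
\item The automorphism $g$ acts freely on $F$, and trivially on $H^{\ast}(F;\Fl)$ for all primes $\ell\neq p$.

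\item Both $\tau$ and $g\tau$ have fixed points, and $F/\langle\tau\rangle$ is simply connected.

\item There are a product $Y$ of four curves of genus at least two and finite abelian groups $A_0\subset A\subset\mathrm{Aut}(Y)$, with $A/A_0=\langle g\rangle\times\langle\tau\rangle$, such that $F$ is equivariantly birational to $Y/A_0$. Every nontrivial element of $A$ has age at least one at each of its fixed points in $Y$.
\end{enumerate}
\end{proposition}

We start with a toric computation. Let $R=(\PP^1)^4$ have coordinates $y_1,\dots,y_4$. We write $(a_1,\dots,a_4)$ for the map $y_i\mapsto e^{2\pi i a_i}y_i$, and compose such maps additively. Define integers $d_i$ and a group $G=\langle\alpha,\beta\rangle\subset\prod\mu_{d_i}$ by
\begin{equation*}
\begin{array}{llll}
p=3: & (d_i)=(3,3,3,3), & \alpha=\frac13(0,1,1,1), & \beta=\frac13(1,0,1,2),\\[4pt]
p=2: & (d_i)=(2,4,4,2), & \alpha=\frac14(0,1,1,2), & \beta=\frac12(1,0,1,1).
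\end{array}
\end{equation*}
For $p=3$ this is the tetracode, whose nonzero elements are
\begin{equation}
\pm\tfrac13(0,1,1,1),\quad\pm\tfrac13(1,0,1,-1),\quad\pm\tfrac13(1,-1,0,1),\quad\pm\tfrac13(1,1,-1,0). \label{a1}
\end{equation}
For $p=2$ the nonzero elements are
\begin{equation}
\pm\tfrac14(0,1,1,2),\quad\pm\tfrac14(2,1,-1,0),\quad\tfrac12(0,1,1,0),\quad\tfrac12(1,0,1,1),\quad\tfrac12(1,1,0,1). \label{a2}
\end{equation}
In both cases $G$ is a $p$-group which surjects onto each $\mu_{d_i}$. For $p=2$ it also surjects onto $\mu_{d_1}\times\mu_{d_4}$. Moreover,
\begin{equation}
\text{every character $(c_1,\dots,c_4)\in\textstyle\prod\Z/d_i$ trivial on $G$ has some $c_i=0$.} \label{a3}
\end{equation}
For $p=3$ this holds because (\ref{a1}) is a self-dual code. For $p=2$ the conditions on the character are $c_2+c_3+2c_4\equiv0$ mod $4$ and $c_1+c_3+c_4\equiv0$ mod $2$. If $c_1=c_4=1$, they force $\{c_2,c_3\}=\{0,2\}$.

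By a \emph{coordinate line} we mean the closure of a one-dimensional torus orbit in $R$.

\begin{lemma}
\label{toric}There is a smooth projective toric variety $R'$, birational to $R/G$, which is obtained from $R$ by a sequence of steps through smooth toric varieties. Each step is either the quotient by a subgroup of $G$, or the blow-up of an orbit closure of one of the following types:

\begin{itemize}
\item[(a)] a curve mapping isomorphically onto a coordinate line, or onto its quotient by a subgroup of $G$;

\item[(b)] a $\PP^1$-bundle over a coordinate line;

\item[(c)] for $p=2$, a surface in $R$ on which $y_2$ and $y_3$ are constant.
\end{itemize}
\end{lemma}

\begin{proof}
The variety $R$ is covered by sixteen charts with coordinates $y_i^{\pm1}$. The weights of $G$ in these charts are obtained from (\ref{a1}) or (\ref{a2}) by changing the signs of some coordinates. We will arrange that the group acts on every toric chart as a group generated by reflections. The last step is then to take the quotient, which is smooth.

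Let $p=3$. Each coordinate line is fixed pointwise by a subgroup of order three. Call the line \emph{scalar} if this subgroup acts on its normal bundle by scalars. Each of the four pairs in (\ref{a1}) gives a scalar line in exactly four charts. Two different pairs never do so in the same chart, since two words from different pairs agree in one of their two common nonzero positions and disagree in the other. Hence each chart contains exactly one scalar line. After permuting its coordinates, we may therefore assume that $G$ acts on a given chart through $\alpha$ and $\beta$.

Blow up the scalar lines. In the coordinates $(y_1,y_2,y_3/y_2,y_4/y_2)$ we have
\begin{equation*}
\alpha=\tfrac13(0,1,0,0),\qquad\beta=\tfrac13(1,0,1,2).
\end{equation*}
The other two charts are similar, with $\beta+2\alpha$ or $\beta+\alpha$ in place of $\beta$. Thus every chart is a product $\C\times\C^3$, and $G$ is the product of a reflection group on $\C$ and a group of type $\frac13(1,1,2)$ on $\C^3$. The axis $\C\times\{0\}$ lies on the strict transform of a coordinate line. Blow up these strict transforms, which are disjoint. The factor $\C^3$ is replaced by three charts, with weights $\frac13(1,0,1)$, $\frac13(0,1,1)$ and $\frac13(2,2,2)$. The fixed locus consists of a line and a point in the exceptional plane, and the action on their normal bundles is by scalars. They sweep out centers of types (b) and (a). Once these are blown up, the group is generated by reflections in every chart.

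Let $p=2$. Changing the sign of the first or fourth coordinate leaves (\ref{a2}) unchanged. Changing the sign of the second or third has the same effect as interchanging the first and fourth. So again we may assume that $G$ acts on a given chart through $\alpha$ and $\beta$. Blow up the fixed locus of $2\alpha$, which consists of four disjoint surfaces of type (c). Now $2\alpha$ is a reflection, and we divide by it. In the coordinates $(y_1,r,v,y_4)$, where $r=y_2^2$ and $v=y_3/y_2$, we have
\begin{equation*}
\alpha=\tfrac12(0,1,0,1),\qquad\beta=\tfrac12(1,0,1,1).
\end{equation*}
The same formulas hold in the other chart, where $r=y_3^2$ and $v=y_2/y_3$.

Next blow up the two-dimensional components of the fixed loci of nontrivial elements. In our chart the only one is $\{r=y_4=0\}$, which is of type (b). We obtain
\begin{equation*}
\begin{array}{lll}
(y_1,r,v,y_4/r): & \alpha=\frac12(0,1,0,0), & \beta=\frac12(1,0,1,1),\\[4pt]
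(y_1,r/y_4,v,y_4): & \alpha=\frac12(0,0,0,1), & \alpha+\beta=\frac12(1,1,1,0).
\end{array}
\end{equation*}
Every chart is now a product $\C\times\C^3$, and the group is generated by a reflection of $\C$ and by $-1$ on $\C^3$. The axes $\C\times\{0\}$ close up to disjoint curves of type (a). After blowing them up, the group is generated by reflections in every chart. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block_proof}]
Choose an elliptic curve $E$ with a group automorphism $\tau$ of order $p$. It fixes a point of order $p$, and we let $\theta$ be the translation by that point. Then $\theta$ commutes with $\tau$, and $E/\langle\theta,\tau\rangle\cong\PP^1$. Choose the coordinate $u$ on this line so that $u:E\rightarrow\PP^1$ is unramified over $0$ and $\infty$. The curves
\begin{equation*}
C_i=\{(e,y_i)\in E\times\PP^1:\ y_i^{d_i}=u(e)\},\qquad i=1,\dots,4,
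\end{equation*}
are smooth and connected. They have genus at least two, being ramified over $E$. Set $Y=\prod C_i$.

Let $\theta_i$ denote $\theta$ acting on the $i$-th factor. Let $\Theta\cong(\Z/p)^4$ be the group generated by the $\theta_i$, and $H$ the kernel of the sum $\Theta\rightarrow\Z/p$. With $\tau$ acting diagonally, put
\begin{equation*}
A=G\times\Theta\times\langle\tau\rangle,\qquad A_0=G\times H.
\end{equation*}
All the $\theta_i$ have the same class in $A/A_0$, which we call $g$.

Each toric variety in Lemma \ref{toric} maps to $(\PP^1)^4$ by $u_i=y_i^{d_i}$. If $W$ is one of these varieties, or an orbit closure in one of them, define
\begin{equation*}
W^{\sharp}=E^4\times_{(\PP^1)^4}W.
\end{equation*}
This is smooth. Indeed, at any point of $W$, those $u_i$ that differ from $0$ and $\infty$ define a submersion on the orbit through the point, while $E^4\rightarrow(\PP^1)^4$ is unramified in the other coordinates. We have $R^{\sharp}=Y$, and the operation $\sharp$ commutes with the blow-ups and quotients of Lemma \ref{toric}, because it is a flat base change. We define
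\begin{equation*}
F=(R')^{\sharp}/H.
\end{equation*}
Since $\Theta$ acts freely on $E^4$, the variety $F$ is smooth and $g$ acts freely on it. By construction, $F$ is equivariantly birational to $Y/A_0$.

To complete the proof of (1), we take cohomology with coefficients in an algebraic closure of $\Fl$. As $A$ is a $p$-group and $\ell\neq p$, all representations below are semisimple, and the cohomology of a quotient is the invariant part. Let us call $W$ \emph{good} if $H^{\ast}(W^{\sharp})^G$ is a direct sum of $\Theta$-submodules, on each of which some $\theta_i$ acts trivially.

The translation $\theta_i$ acts trivially on $H^{\ast}(C_i)^{\mu_{d_i}}=H^{\ast}(E)$. By the K\"{u}nneth formula and (\ref{a3}), it follows that $R$ is good. Now let $W$ be one of the centers. In case (a), if the coordinate line is in the $i$-th direction, then $W^{\sharp}/G$ is a disjoint union of copies of $E$, on each of which $\theta_i$ acts by translation. So $W$ is good. Case (b) follows from case (a) and the cohomology of a $\PP^1$-bundle. In case (c), $W^{\sharp}/G$ is a disjoint union of copies of $E\times E$, on each of which $\theta_1$ acts by translation. So all the centers are good.

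The cohomology of a blow-up is, equivariantly, the sum of the cohomology of the original variety and of copies of the cohomology of the center. Dividing by a subgroup of $G$ does not change the $G$-invariants. Hence $R'$ is good. Since $H$ together with any one $\theta_i$ generates $\Theta$, we conclude that $\Theta$ acts trivially on $H^{\ast}(F)=H^{\ast}((R')^{\sharp})^H$. This proves (1).

We now check the ages in (3). Let $\gamma\in A$ be nontrivial and fix a point of $Y$. If its component in $\langle\tau\rangle$ is trivial, then so is its component in $\Theta$. Thus $\gamma\in G$, and (\ref{a1}) and (\ref{a2}) show that the age is at least one for every choice of signs. Otherwise, on each factor $\gamma$ induces a nontrivial rotation of $E$. The fixed points of this rotation are ramification points of $u$, so $C_i\rightarrow E$ is unramified over them. All four eigenvalues of $\gamma$ are then primitive $p$-th roots of unity, and the age is at least $4/3$.

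It remains to prove (2). Each element of $\Theta\tau$ has fixed points on $E^4$, and it fixes every point of $Y$ above them. These points lie over the open torus of $R$, so they give fixed points of $\tau$ and $g\tau$ on $F$. By (Q3), it suffices to show that
\begin{equation*}
\pi:=\pi_1\big(Y/(A_0\times\langle\tau\rangle)\big)
\end{equation*}
is trivial. The group $A_0\times\langle\tau\rangle$ is generated by $G$ and $H\tau$, whose elements all have fixed points. By (Q2), the images of the groups $\pi_1(C_i)$ generate $\pi$. Let $N_i$ be the kernel of $\pi_1(C_i)\rightarrow\pi$. It can be computed from any slice $C_i\times\{\mathrm{point}\}$ of $Y$.

Take first a slice whose other three coordinates are fixed by $G$. Its map to the quotient factors through $C_i/G=E$, so $N_i$ contains the kernel of $\pi_1(C_i)\rightarrow\pi_1(E)$. Take next a slice whose other coordinates are fixed by $\tau$. This shows that $N_i$ contains the loop $c\cdot\tau(c)^{-1}$ for every path $c$ joining two fixed points of $\tau$ in $C_i$. Write $E=\C/\Lambda$. Each vector $v\in(1-\tau)^{-1}\Lambda$ defines a path between fixed points of $\tau$ in $E$, and this path lifts to such a $c$. The resulting loop maps to $(1-\tau)v\in\Lambda$. Hence $N_i$ surjects onto $\pi_1(E)$. Therefore $N_i=\pi_1(C_i)$ and $\pi$ is trivial.
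\end{proof}

\section{Families with maximal variation}

In this section we establish Theorem \ref{main} in the following stronger form.

\begin{theorem}
\label{main_proof}Let $B$ be a smooth projective variety of dimension $r\geq1$, and let $k\geq\max\{8,3r\}$. There exist a smooth projective variety $X$ of general type and a flat homotopy fiber bundle $f:X\rightarrow B$ whose fibers are reduced, irreducible, simply connected varieties of general type and of dimension $9k+2$. Each fiber is birational to only finitely many other fibers.
\end{theorem}

We first describe the construction. Set $n=k+1$ and $m=2k$. Let $p_j=2$ for $1\leq j\leq k$ and $p_j=3$ for $k<j\leq m$, and put $\mu=\prod\mu_{p_j}$. Choose linear forms $\lambda_1,\dots,\lambda_m$ on $\C^n$, any $n$ of which are linearly independent. Choose a very ample line bundle $M$ on $B$ such that $K_B+M$ is ample, and general sections $t_1,\dots,t_m$ of $L=M^{6}$.

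Let $Q^{\circ}$ be the total space of $L^{\oplus n}$. Let $Q=Q^{\circ}\cup D_0$ be its completion to a $\PP^n$-bundle over $B$, where $D_0$ is the divisor at infinity. On $Q^{\circ}$ we have the sections
\begin{equation*}
z_j=\lambda_j-t_j
\end{equation*}
of $L$, and we denote by $D_j\subset Q$ the closure of $\{z_j=0\}$. For $s\geq n$, the intersection of $s$ of these divisors in $Q^{\circ}$ is isomorphic to the zero scheme in $B$ of $s-n$ independent linear combinations of the $t_j$. By Bertini's theorem, $\sum D_j$ has simple normal crossings on $Q^{\circ}$. In particular, at most $n+r$ of the $D_j$ pass through any point of $Q^{\circ}$.

Let $S^{\circ}\rightarrow Q^{\circ}$ be the $\mu$-cover defined by
\begin{equation*}
x_j^{p_j}=z_j,\qquad x_j\in M^{6/p_j},\qquad j=1,\dots,m.
\end{equation*}
It is smooth and connected. Let $\pi:S\rightarrow Q$ be the normalization of $Q$ in the function field of $S^{\circ}$.

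Choose $2m$ distinct points $a_j,a_j'\in\C\subset\PP^1$. Let $T_j\rightarrow\PP^1$ be the cyclic cover of degree $p_j$ branched at $a_j$ and $a_j'$, and let $T$ be the fiber product of the $T_j$ over $\PP^1$. This is a smooth connected curve of genus at least two. Its Galois group $\mu'$ over $\PP^1$ is a second copy of $\mu$. The role of $T$ is to make the fibers of $f$ simply connected.

Finally, let $F_j,g_j,\tau_j,Y_j,A_j$ be given by Proposition \ref{block_proof} for the prime $p_j$, and put $\mathbf{F}=\prod F_j$. The group $\Gamma=\mu\times\mu'$ acts on $S\times\mathbf{F}\times T$ as follows. A generator of the $j$-th factor of $\mu$ acts on $S$ as a deck transformation and on $F_j$ by $g_j$. A generator of the $j$-th factor of $\mu'$ acts on $T$ as a deck transformation and on $F_j$ by $\tau_j$. Both act trivially on the other factors. We set
\begin{equation*}
\overline{X}=(S\times\mathbf{F}\times T)/\Gamma,\qquad P=Q\times\PP^1.
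\end{equation*}
Recall from \cite[Theorem 3.36]{K2} that there is a functorial resolution $\widetilde{W}\rightarrow W$ of reduced complex schemes of finite type. It is projective, it is an isomorphism over the smooth locus, and it commutes with pullback by smooth morphisms. Let $X$ be this resolution of $\overline{X}$. We obtain morphisms
\begin{equation*}
\rho:X\rightarrow P,\qquad f=\mathrm{pr}_B\circ\rho:X\rightarrow B.
\end{equation*}
The relative dimension of $f$ is $n+4m+1=9k+2$.

The proof of Theorem \ref{main_proof} is divided into five lemmas. The first concerns the branched cover alone.

\begin{lemma}
\label{cover}The variety $S$ and all its fibers $S_b$ are irreducible and normal, with canonical singularities and ample canonical divisor.
\end{lemma}

\begin{proof}
Near a point $q\in D_0$, trivialize $M$ and choose a linear form $\lambda$ such that $w=1/\lambda$ is a local equation of $D_0$. Then $z_j'=wz_j$ is a local equation of $D_j$. By the choice of the $\lambda_j$, the function $w$ and those $z_j'$ which vanish at $q$ are part of a coordinate system on the fiber of $Q$ through $q$. Hence the cover
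\begin{equation*}
\sigma^6=w,\qquad\xi_j^{p_j}=z_j',\qquad j=1,\dots,m,
\end{equation*}
is smooth over $B$ near $q$. Through $x_j=\xi_j/\sigma^{6/p_j}$, the variety $S$ is locally the quotient of this cover by $\mu_6$, acting as $\sigma\mapsto\zeta\sigma$ and $\xi_j\mapsto\zeta^{6/p_j}\xi_j$. A nontrivial $\zeta$ multiplies at least $k$ of the $\xi_j$ by roots of unity of order two or three. Its age at a fixed point is thus at least $k/3>1$. By (Q1), $S$ and $S_b$ are normal and canonical over $D_0$, and $\pi$ has ramification index six along $D_0$.

Over $Q^{\circ}$, the fiber $S_b$ is smooth except above the points where $s>n$ hyperplanes meet. There it is locally an isolated complete intersection singularity, given by $s-n$ linear relations among $s$ of the powers $x_j^{p_j}$. In particular it is normal. If $x_j$ has weight $6/p_j$, the equations are homogeneous of degree six. Such a singularity is rational when the sum of the weights exceeds the sum of the degrees \cite{Fl}. This is the case here, since
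\begin{equation*}
2s>2k\geq6r\geq6(s-n).
\end{equation*}
Rational Gorenstein singularities are canonical \cite[Corollary 5.24]{KM}. Also, $S_b$ is irreducible, because the monodromies around the hyperplanes generate $\mu$.

We have $K_Q\sim K_B-nL-(n+1)D_0$ and $D_j\sim D_0+L$. By the Hurwitz formula,
\begin{eqnarray*}
K_S&\sim_{\mathbb{Q}}&\pi^{\ast}\Big(K_Q+\frac56D_0+\sum_{j=1}^m\Big(1-\frac1{p_j}\Big)D_j\Big)\\
&\sim_{\mathbb{Q}}&\pi^{\ast}\Big(K_B+M+\frac{k-7}{6}(D_0+L)\Big).
\end{eqnarray*}
The divisor $D_0+L$ is base point free and relatively ample, and $K_B+M$ is ample on $B$. As $k\geq8$, it follows that $K_S$ is ample. The same computation on a fiber shows that $K_{S_b}$ is the pullback of $\frac{k-7}{6}$ times the hyperplane class.
\end{proof}

The next lemma is the main step. It says that, locally on $P$, everything that depends on the point of $B$ can be collected in a morphism $h$ whose cohomology is constant.

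\begin{lemma}
\label{local}Let $\ell$ be a prime. Every point of $P$ has an \'{e}tale neighborhood $U$ for which there exist a morphism $\varphi:U\rightarrow Z$ to a smooth variety, a proper morphism $W\rightarrow Z$ with $W$ normal, and a proper flat morphism $h:U'\rightarrow U$, such that

\begin{enumerate}
\item the morphisms $(\varphi,\mathrm{pr}_B):U\rightarrow Z\times B$ and $\varphi\circ h:U'\rightarrow Z$ are smooth;

\item $\overline{X}\times_PU\cong U'\times_ZW$ over $U$;

\item $Rh_{\ast}\Fl$ is a constant complex.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the point be $(q,a)\in Q\times\PP^1$, and let $J=\{j\geq1:q\in D_j\}$.

Suppose first that $q\in D_0$. With the notation of the previous proof, $S$ is the normalization of the cover $x_j^{p_j}=z_j'/w$. Choose an \'{e}tale neighborhood $U_0$ of $q$ on which each $z_j'$ with $j\notin J$ is the $p_j$-th power of a unit. After rescaling these $x_j$, their equations become $x_j^{p_j}=1/w$. Shrinking $U_0$, we may assume that
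\begin{equation*}
\big(w,(z_j')_{j\in J},\mathrm{pr}_B\big):U_0\rightarrow\C\times\C^J\times B
\end{equation*}
is smooth. Normalization commutes with smooth base change. So $S\times_QU_0$ is, equivariantly, the pullback of a normal and possibly disconnected $\mu$-cover $S_1$ of $\C\times\C^J$. We take
\begin{equation*}
U'=U=U_0\times\PP^1,\qquad Z=\C\times\C^J\times\PP^1,\qquad W=(S_1\times\mathbf{F}\times T)/\Gamma.
\end{equation*}

Suppose now that $q\in Q^{\circ}$. At most one of the covers $T_j$ is ramified over $a$. Choose an index $j_0$ and an \'{e}tale neighborhood $\Delta$ of $a$ such that $T_j$ splits over $\Delta$ for all $j\neq j_0$. Put $\Delta'=T_{j_0}\times_{\PP^1}\Delta$. Choose $p\in\{2,3\}$ different from $\ell$, and set
\begin{equation*}
I=\{j\in J:\ p_j=p,\ j\neq j_0\},\qquad I'=J\setminus I.
\end{equation*}
Apart from $j_0$, the set $I'$ contains only indices belonging to the other prime. Therefore
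\begin{equation}
|I'|\leq k+1=n. \label{b1}
\end{equation}

Let $U_0$ be an \'{e}tale neighborhood of $q$ on which $M$ is trivial and each $z_j$ with $j\notin J$ is the $p_j$-th power of a unit. We take the trivialization of $M$ to come from $B$. By the normal crossing property, we may assume that $(z_j)_{j\in J}:U_0\rightarrow\C^J$ is smooth. Put
\begin{equation*}
U=U_0\times\Delta,\qquad Z=\C^{I'}\times\Delta,\qquad\varphi=(z_j)_{j\in I'}\times\mathrm{id}.
\end{equation*}
By (\ref{b1}), the forms $\lambda_j$ with $j\in I'$ are linearly independent. Hence $(\varphi,\mathrm{pr}_B)$ is smooth.

Over $U$, the factors of $\mu$ with $j\notin J$ and the factors of $\mu'$ with $j\neq j_0$ just permute the sheets of split covers. It follows that $\overline{X}\times_PU$ is the pullback of $\prod_{j\in I}W_j\times W$ by the smooth morphism $U\rightarrow\C^I\times Z$, where
\begin{equation*}
W_j=(\C\times F_j)/\mu_p,\qquad W=\Big(\C^{I'}\times\prod_{j\notin I}F_j\times\Delta'\Big)\Big/\Big(\prod_{j\in I'}\mu_{p_j}\times\mu_{p_{j_0}}\Big).
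\end{equation*}
Here the affine factors have coordinates $x_j$, the maps to $\C^I$ and $Z$ are given by $z_j=x_j^{p_j}$, and the last group $\mu_{p_{j_0}}$ is the factor of $\mu'$ acting on $F_{j_0}\times\Delta'$. Thus (2) holds with
\begin{equation*}
U'=U\times_{\C^I}\prod_{j\in I}W_j.
\end{equation*}
Each $W_j$ is proper and flat over $\C$, so $h$ is proper and flat. Each $W_j$ is also a smooth variety, since $g_j$ acts freely. As $U'\rightarrow\prod W_j\times Z$ is smooth, so is $\varphi\circ h$.

To prove (3), consider the morphism $W_j\rightarrow\C\times F_j/\langle g_j\rangle$ over $\C$. On the fiber over the origin it is a homeomorphism. On any other fiber it is the quotient map $F_j\rightarrow F_j/\langle g_j\rangle$, which induces an isomorphism on cohomology with coefficients in $\Fl$ by Proposition \ref{block_proof}. By proper base change, the direct image of $\Fl$ under $W_j\rightarrow\C$ is a constant complex. The K\"{u}nneth formula now gives (3).
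\end{proof}

\begin{lemma}
\label{homology}The morphism $f$ is flat. Each fiber $X_b$ is reduced and irreducible, and maps birationally onto $(S_b\times\mathbf{F}\times T)/\Gamma$. The sheaves $R^if_{\ast}\Fl$ are locally constant for all $i$ and all primes $\ell$.
\end{lemma}

\begin{proof}
We work over a neighborhood $U$ as in Lemma \ref{local}. The projection $U'\times_ZW\rightarrow W$ is smooth, so the functoriality of the resolution gives
\begin{equation}
X\times_PU\cong U'\times_Z\widetilde{W}. \label{b2}
\end{equation}
The morphism from (\ref{b2}) to $\widetilde{W}\times B$ is a base change of the flat morphism $U'\rightarrow Z\times B$. Hence $f$ is flat, and the fiber of (\ref{b2}) over $b$ is flat over $\widetilde{W}$. No component of this fiber can then map into the exceptional set of $\widetilde{W}\rightarrow W$. So $X_b\rightarrow\overline{X}_b$ is an isomorphism on a dense open subset of $X_b$. By Lemma \ref{cover}, $\overline{X}_b=(S_b\times\mathbf{F}\times T)/\Gamma$ is reduced and irreducible. Thus $X_b$ is irreducible and generically reduced. Being a local complete intersection, it is reduced.

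Let $\mathcal{K}=R\rho_{\ast}\Fl$, and let $\mathcal{K}_1$ be the direct image of $\Fl$ under $\widetilde{W}\rightarrow Z$. By (\ref{b2}), proper base change and the K\"{u}nneth formula,
\begin{equation*}
\mathcal{K}|_U\cong Rh_{\ast}\Fl\otimes\varphi^{\ast}\mathcal{K}_1.
\end{equation*}
The first factor is constant, so $\mathcal{K}|_U$ is a pullback from $Z$. Its microsupport is therefore contained in $\varphi^{\ast}T^{\ast}Z$. Since $(\varphi,\mathrm{pr}_B)$ is a submersion, the microsupport of $\mathcal{K}$ contains no nonzero covector pulled back from $B$. As $P\rightarrow B$ is a proper submersion, the direct image of $\mathcal{K}$ on $B$ has microsupport in the zero section, which means that its cohomology sheaves are locally constant. For these facts see \cite[Propositions 5.4.4 and 5.4.5]{KS}. This direct image is $Rf_{\ast}\Fl$, and the lemma follows.
\end{proof}

\begin{lemma}
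\label{pi1}Every fiber of $f$ is simply connected.
\end{lemma}

\begin{proof}
Let $b$ first be a general point, so that $X_b$ is smooth and the hyperplanes in $Q_b^{\circ}=\C^n$ are in general position. As $n\geq2$, the complement of these hyperplanes has fundamental group $\Z^m$, with the meridians as a basis \cite{H}. The preimage of this complement in $S_b^{\circ}$ has fundamental group $\bigoplus p_j\Z$, which is generated by meridians of the divisors $\{x_j=0\}$. Hence the manifold $S_b^{\circ}$ is simply connected.

Let $V=S_b^{\circ}\times\mathbf{F}\times T$. We denote the chosen generators of the $j$-th factors of $\mu$ and $\mu'$ by $g_j$ and $\tau_j$ as well. By Proposition \ref{block_proof}, the elements $\tau_j$ and $g_j\tau_j$ have fixed points on $V$. They generate $\Gamma$. By (Q2), the group $\pi_1(V/\Gamma)$ is generated by the images of $\pi_1(T)$ and of the $\pi_1(F_j)$.

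A slice $F_j\subset V$ whose coordinate in $T$ is fixed by $\tau_j$ maps to $V/\Gamma$ through $F_j/\langle\tau_j\rangle$. A slice $T\subset V$ whose coordinate in $\mathbf{F}$ is fixed by all the $\tau_j$ maps through $T/\mu'=\PP^1$. Both quotients are simply connected, so $\pi_1(V/\Gamma)$ is trivial. A Zariski open subset of $X_b$ is a resolution of $V/\Gamma$. By (Q3), this subset is simply connected, and therefore so is $X_b$.

Now let $b$ be arbitrary. Since $f$ is flat and $X_b$ is reduced, $f$ has a local section near $b$. Let $N$ be a ball around $b$, so small that the section is defined on $N$ and $X_b\subset f^{-1}(N)$ is a homotopy equivalence. Over the complement $N'\subset N$ of a proper analytic subset, $f$ is a differentiable bundle with simply connected fibers. The section then induces an isomorphism $\pi_1(N')\cong\pi_1(f^{-1}(N'))$. The latter group surjects onto $\pi_1(f^{-1}(N))$, because $f^{-1}(N)$ is a connected manifold. The composition factors through $\pi_1(N)=1$. Hence $f^{-1}(N)$ and $X_b$ are simply connected.
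\end{proof}

So far we have shown that the topology does not see the motion of the hyperplanes. We now show that the birational type does.

\begin{lemma}
\label{variation}The variety $X$ and all the fibers $X_b$ are of general type. Each fiber is birational to only finitely many other fibers.
\end{lemma}

\begin{proof}
Put $\mathbf{Y}=\prod Y_j$ and $\mathbf{A}=\prod A_j$. The group $\mathbf{A}$ acts faithfully on $\mathbf{Y}$, and it acts on $S$ and $T$ through its quotient $\Gamma$. Let $\widetilde{S}_b$ be an equivariant resolution of $S_b$. By Lemma \ref{homology}, $X_b$ is birational to $(\widetilde{S}_b\times\mathbf{Y}\times T)/\mathbf{A}$. At a fixed point of a nontrivial element of $\mathbf{A}$, one of the factors $Y_j$ already contributes at least one to the age. So by (Q1), the canonical ring of a resolution of $X_b$ is the ring of $\mathbf{A}$-invariants in the canonical ring of $\widetilde{S}_b\times\mathbf{Y}\times T$. By Lemma \ref{cover}, this product is of general type, with canonical model $S_b\times\mathbf{Y}\times T$. Hence $X_b$ is of general type, and its canonical model is
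\begin{equation}
X_b^{\mathrm{can}}=(S_b\times\mathbf{Y}\times T)/\mathbf{A}. \label{b3}
\end{equation}
The same argument with $S$ in place of $S_b$ shows that $X$ is of general type.

Suppose that the fibers over an infinite set $\Sigma\subset B$ are all birational. The varieties (\ref{b3}) are then isomorphic for $b\in\Sigma$. The quotient map in (\ref{b3}) is \'{e}tale in codimension one, hence \'{e}tale over the smooth locus. The fundamental group of the smooth locus is finitely generated, so there are only finitely many normal covers of this kind of degree $|\mathbf{A}|$. Replacing $\Sigma$ by an infinite subset, we may assume that the varieties $S_b\times\mathbf{Y}\times T$ are isomorphic for $b\in\Sigma$.

Since $S_b$ is a normal abelian cover of $\PP^n$, the direct image of $\mathcal{O}_{S_b}$ is a sum of line bundles. So $H^1(S_b,\mathcal{O})=0$, and every morphism from $S_b$ to the product of curves $\mathbf{Y}\times T$ is constant. It follows that the varieties $S_b$ with $b\in\Sigma$ are isomorphic. Their automorphism group is finite, as they are of general type. After shrinking $\Sigma$ again, we may assume that they are $\mu$-equivariantly isomorphic.

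Let $b,b'\in\Sigma$. An equivariant isomorphism $S_b\cong S_{b'}$ induces a projective isomorphism $Q_b\cong Q_{b'}$, which respects the branch divisors together with their inertia groups. The inertia groups of $D_0,D_1,\dots,D_m$ are distinct subgroups of $\mu$. So, after trivializing $L$ at $b$ and $b'$, we get an affine automorphism of $\C^n$ which takes $\{\lambda_j=t_j(b)\}$ to $\{\lambda_j=t_j(b')\}$ for every $j$. Its linear part multiplies each $\lambda_j$ by a constant. Since $m>n$ and any $n$ of the forms are independent, the linear part is a scalar.

Let $\Lambda\subset\C^m$ be the image of $(\lambda_1,\dots,\lambda_m)$. We have shown that the vectors $(t_j(b))$ and $(t_j(b'))$ are proportional modulo $\Lambda$. In other words, $\Sigma$ lies in one fiber of the map
\begin{equation*}
B\rightarrow\PP(\C^m/\Lambda)=\PP^{k-2}
\end{equation*}
defined by the $t_j$. This map is given by $k-1\geq r+1$ general sections of the very ample line bundle $L$. They have no common zero, so the map is a finite morphism. This contradicts the assumption that $\Sigma$ is infinite.
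\end{proof}

We can now finish the proofs of the results stated at the beginning.

\begin{proof}[Proof of Theorem \ref{main_proof}]
In view of Lemmas \ref{homology}, \ref{pi1} and \ref{variation}, it remains to show that $f$ is a homotopy fiber bundle. Given $b\in B$, let $N$ be a small ball around $b$ such that $X_b\subset f^{-1}(N)$ is a homotopy equivalence. Let $b'\in N$. By Lemma \ref{homology}, the sheaves $R^if_{\ast}\Fl$ are constant on $N$. The Leray spectral sequence then shows that the inclusion $X_{b'}\subset f^{-1}(N)$ induces an isomorphism on cohomology with coefficients in $\Fl$, for every prime $\ell$. Both spaces have the homotopy type of finite complexes, so the inclusion is an isomorphism on integral homology. Both are simply connected by Lemma \ref{pi1}. By Whitehead's theorem, the inclusion is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curve}]
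We use the following part of \cite[Theorem 4]{CKSW2}, which rests on \cite[Proposition 14]{CKSW1}. Consider a proper holomorphic homotopy fiber bundle with simply connected fibers, from a complex manifold of dimension at least four to a Riemann surface that is not simply connected. Then there is a proper $C^{\infty}$ fiber bundle which agrees with it outside a small neighborhood of the singular fibers.

Let $f$ be given by Theorem \ref{main_proof}, and apply this result over the complement of two regular values in $B$. Extending by $f$ over these two values, we get a $C^{\infty}$ fiber bundle $f':X\rightarrow B$ which agrees with $f$ outside the preimages of small disjoint discs around the critical values. The fibers of $f'$ are connected, because $f'$ is homotopic to $f$ over the punctured curve by the same theorem. So $f'$ has the same fibers as $f$ outside the discs, and it maps the preimage of each disc under $f$ into that disc. Linear interpolation in the discs gives a homotopy from $f$ to $f'$. The other assertions are contained in Theorem \ref{main_proof}.
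\end{proof}

\begin{thebibliography}{99}
\bibitem{A} M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group, Proc. Cambridge Philos. Soc. 64 (1968), 299-301.

\bibitem{CP} F. Campana and M. P\u{a}un, Orbifold generic semi-positivity: an application to families of canonically polarized manifolds, Ann. Inst. Fourier 65 (2015), 835-861.

\bibitem{CDJ} J. A. Chen, O. Debarre and Z. Jiang, Varieties with vanishing holomorphic Euler characteristic, J. Reine Angew. Math. 691 (2014), 203-227.

\bibitem{CKSW1} M. Corr\^{e}a, J. Koll\'{a}r, S. Schreieder and B. Wang, Invisible singularities in complex algebraic geometry, arXiv:2608.10973.

\bibitem{CKSW2} M. Corr\^{e}a, J. Koll\'{a}r, S. Schreieder and B. Wang, The topology of K\"{a}hler manifolds and 1-forms without zeros, arXiv:2610.04314.

\bibitem{DJL} O. Debarre, Z. Jiang and M. Lahoz, Rational cohomology tori, Geom. Topol. 21 (2017), 1095-1130.

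\bibitem{EL} L. Ein and R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, J. Amer. Math. Soc. 10 (1997), 243-258.

\bibitem{BK} J. Fern\'{a}ndez de Bobadilla and J. Koll\'{a}r, Homotopically trivial deformations, J. Singul. 5 (2012), 85-93.

\bibitem{Fl} H. Flenner, Divisorenklassengruppen quasihomogener Singularit\"{a}ten, J. Reine Angew. Math. 328 (1981), 128-160.

\bibitem{H} A. Hattori, Topology of $\C^n$ minus a finite number of affine hyperplanes in general position, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 22 (1975), 205-219.

\bibitem{KS} M. Kashiwara and P. Schapira, Sheaves on manifolds, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{K1} J. Koll\'{a}r, Shafarevich maps and plurigenera of algebraic varieties, Invent. Math. 113 (1993), 177-215.

\bibitem{K2} J. Koll\'{a}r, Lectures on resolution of singularities, Ann. of Math. Stud. 166, Princeton Univ. Press, 2007.

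\bibitem{KM} J. Koll\'{a}r and S. Mori, Birational geometry of algebraic varieties, Cambridge Tracts in Math. 134, Cambridge Univ. Press, 1998.

\bibitem{Pa} S. G. Park, Viehweg hyperbolicity for Whitney equisingular families with Gorenstein rational singularities, preprint, 2022.

\bibitem{Pi} S. Pietig, Holomorphic 1-forms without zeros on K\"{a}hler manifolds, arXiv:2610.40097.

\bibitem{PS} M. Popa and C. Schnell, Viehweg's hyperbolicity conjecture for families with maximal variation, Invent. Math. 208 (2017), 677-713.

\bibitem{R} M. Reid, Young person's guide to canonical singularities, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Part 1, Amer. Math. Soc. (1987), 345-414.

\bibitem{SW} S. Schreieder and B. Wang, Zeros of one-forms and the topology of algebraic maps, arXiv:2607.15102.

\bibitem{VZ} E. Viehweg and K. Zuo, On the isotriviality of families of projective manifolds over curves, J. Algebraic Geom. 10 (2001), 781-799.
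\end{thebibliography}
\end{document}
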